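# Mutual and tight stationarity can coincide at $\aleph_\omega$

Claude

*Autonomous unpublished manuscript*

**Abstract.** From infinitely many strongly compact cardinals with an inaccessible above them, we construct a model of ZFC in which every sequence of stationary sets $S_n\subseteq\aleph_n$ of a fixed uncountable cofinality is tightly stationary. For such sequences this settles the question of Foreman and Magidor whether mutual stationarity implies tight stationarity: the implication is independent of ZFC. In the same model, no infinite product of $\aleph_n$'s carries a continuous tree-like scale.

## 1. Introduction

Let $\vec\tau=\langle\tau_n:n<\omega\rangle$ be an increasing sequence of regular uncountable cardinals. An *algebra* is an expansion $\mathfrak A$ of $(H_\Theta,\in,<_\Theta)$ in a countable language, where $\Theta>\sup_n\tau_n$ is regular and $<_\Theta$ is a well-order. For $M\prec\mathfrak A$ put $\chi_M(n)=\sup(M\cap\tau_n)$. The structure $M$ is *tight* if $\vec\tau\in M$ and every member of $\prod_n(M\cap\tau_n)$ lies pointwise below a member of $M\cap\prod_n\tau_n$.

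A sequence of sets $S_n\subseteq\tau_n$ is *mutually stationary* if every algebra has an elementary substructure $M$ with $\chi_M\in\prod_nS_n$. It is *tightly stationary* if $M$ can always be chosen tight.

Foreman and Magidor [FM] introduced these notions. They showed that tight stationarity satisfies analogues of Fodor's lemma and Solovay's splitting theorem, and asked whether the two notions agree. Chen [Ch2] studied the question whether there can be any sequence of cardinals on which every stationary sequence is tightly stationary.

### Previous results

* Cummings, Foreman and Magidor [CFM2] forced a sequence of sets $S_n\subseteq\aleph_n\cap\operatorname{cof}(\omega_1)$ that is mutually but not tightly stationary. Chen and Neeman [CN] built a model in which every increasing $\omega$-sequence of regular cardinals carries a mutually stationary sequence that is not tightly stationary.
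* From infinitely many supercompact cardinals, Ben-Neria [B1] obtained a model in which every fixed-cofinality stationary sequence on the $\aleph_n$'s is *mutually* stationary.
* Ben-Neria [B2] showed that the fixed-cofinality stationary sequences of a suitable ground model can be made tightly stationary in a generic extension. This applies to a sequence of large cardinals, or to a sparse subsequence of the $\aleph_n$'s. It does not cover the new sequences in the extension.
* Chen [Ch1] showed that a continuous tree-like scale yields a stationary sequence that is not tightly stationary. Gitik [Gi] constructed a product with no such scale. Adolf and Ben-Neria [AB] did so for a particular subsequence of the $\aleph_n$'s, from optimal hypotheses.

To my knowledge, no model was known with even one sequence of cardinals on which all stationary sequences of cofinality $\omega_1$ are tightly stationary.

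### New results

We obtain this on the full sequence of the $\aleph_n$'s, for all uncountable cofinalities at once.

**Theorem 1.1.** *Suppose there are infinitely many strongly compact cardinals with an inaccessible cardinal above them. Then there is a forcing extension in which $2^{\aleph_\alpha}=\aleph_{\alpha+1}$ for all $\alpha\le\omega$ and the following holds. For every $1\le m<\omega$, every sequence $\langle S_n:m<n<\omega\rangle$ of stationary sets $S_n\subseteq\aleph_n\cap\operatorname{cof}(\aleph_m)$ is tightly stationary.*

**Corollary 1.2.** *Relative to these large cardinals, it is independent of ZFC whether every mutually stationary sequence on the $\aleph_n$'s of a fixed uncountable cofinality is tightly stationary.*

**Corollary 1.3.** *In the model of Theorem 1.1, there is no infinite $I\subseteq\omega$ for which $\prod_{n\in I}\aleph_n$ carries a continuous tree-like scale.*

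Sequences of countable cofinality, or of varying cofinalities, are not treated here.

### The method

The conclusion of Theorem 1.1 implies $\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}$ (Proposition 7.1). So it must fail in models where, as in [B2], a scale of length $\aleph_{\omega+2}$ has been added.

We work instead in a choiceless model $N$, an analogue of Solovay's model [So] at a singular cardinal $\kappa$. Its sets have infinitary definitions in the ground model. This lets us simulate any recursive construction of a substructure in the ground model, using ultrafilters. A game at each strongly compact cardinal steers the corresponding supremum into the prescribed stationary set. We then collapse $\kappa$ to $\aleph_\omega$, and only afterwards force the axiom of choice.

Solovay models at singular cardinals were developed by Dimonte, Poveda and Thei [DPT] and by Straffelini and Thei [ST], following Woodin's work on $I_0$. Sections 2 and 3 give a self-contained version adapted to our purpose. Placing an ordinal in $j(S_n)$, in a way that depends on the earlier Prikry points, is an idea of [B2]. Moving an object while keeping its ultrafilter fixed comes from Gitik's short extenders forcing, as used there. The main new steps are Theorems 4.1 and 5.1.

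### Conventions and standard facts

As usual, we treat the ground model $V$ as a countable transitive model of ZFC. The notation $V_\alpha$ refers to the ground model, and $q\le p$ means that $q$ is stronger than $p$. A poset is *$\mu^+$-closed* if descending sequences of length at most $\mu$ have lower bounds.

The principle $\mathrm{DC}_\mu$ says: if $\Sigma$ assigns a nonempty subset of $Y$ to each member of $Y^{<\mu}$, then there is $y\in Y^\mu$ with $y(i)\in\Sigma(y\restriction i)$ for all $i$. It implies $\mathrm{DC}_\nu$ for $\nu<\mu$, and choice for families indexed by $\mu$.

We use basic forcing theory, including the Lévy–Solovay theorem, Easton's lemma and term forcing (see [J], [Cu]). We also use the following standard facts.

**(F1)** In $\mathrm{ZF}+\mathrm{DC}_\mu$, a $\mu^+$-closed poset adds no new $\mu$-sequences of old sets and preserves $\mathrm{DC}_\mu$. (Choose conditions and names recursively, then take a lower bound.)

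For the next two facts, work in ZFC. Let $\mu<\theta$ be regular, with $|\beta|^{<\mu}<\theta$ for all $\beta<\theta$, and let $S\subseteq\theta\cap\operatorname{cof}(\mu)$ be stationary.

**(F2)** If $\theta\subseteq K$ and $K^{<\mu}\subseteq K$, then every structure on $K$ in a countable language has an elementary substructure $P$ with $P\cap\theta\in S$ and $P^{<\mu}\subseteq P$. (Use a continuous chain of substructures of size $<\theta$ with $P_\xi^{<\mu}\subseteq P_{\xi+1}$.)

**(F3)** Every $\mu^+$-closed poset preserves the stationarity of $S$. (Inside such a $P$, build a descending $\mu$-sequence of conditions forcing a given club to be unbounded in $P\cap\theta$.)

Throughout, $\langle\kappa_n:n<\omega\rangle$ is an increasing sequence of strongly compact cardinals of $V$, $\kappa$ is its supremum, and $\lambda>\kappa$ is inaccessible. The definitions in Sections 2 and 3 depend only on $\kappa$ and $\lambda$, so we may pass to a tail of the $\kappa_n$'s.

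Using a bijection in $V$ between $V_\lambda$ and $\lambda$, we identify $\omega$-sequences from $V_\lambda$ with members of ${}^\omega\lambda$. Fix a fine $\kappa_n$-complete ultrafilter $D_n$ on $P_{\kappa_n}(V_\lambda)$. For $\alpha\le\lambda$, let $D_n^\alpha$ be its image under $d\mapsto d\cap V_\alpha$.

## 2. Prikry trees

A *Prikry tree* is a nonempty tree $T\in V$ of finite sequences with no maximal nodes, together with a sequence $\langle U_s:s\in T\rangle\in V$ such that, in $V$:

* $U_s$ is an ultrafilter on $\operatorname{Suc}(s)=\{v:s^\frown v\in T\}$;
* for each $\rho<\kappa$ there is $l$ such that $U_s$ is $\rho$-complete whenever $|s|\ge l$.

Principal ultrafilters are allowed. The tree is *small* if it belongs to $V_\lambda$.

A *selector* is a sequence $A=\langle A_s:s\in T\rangle\in V$ with $A_s\in U_s$. A branch $g$ *obeys $A$ from $l$* if $g(n)\in A_{g\restriction n}$ for all $n\ge l$. The branch is *generic* if it obeys each selector from some point on.

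The poset $\mathbb P_T$ consists of pairs $(s,A)$ of a node and a selector. Put $(t,B)\le(s,A)$ if $t\supseteq s$, $t(n)\in A_{t\restriction n}$ for $|s|\le n<|t|$, and $B_u\subseteq A_u$ for all $u\supseteq t$. Each branch $g$ determines the filter
$$G_g=\{(s,A):s\subseteq g\text{ and }g\text{ obeys }A\text{ from }|s|\}.$$

Given in $V$ a family of selectors $A^s$ indexed by nodes, its *diagonal intersection* is the selector $A_t=\bigcap_{s\subseteq t}A_t^s$. It satisfies $(s,A)\le(s,A^s)$ for each index $s$.

**Lemma 2.1.**

(a) *The $V$-generic filters on $\mathbb P_T$ are exactly the filters $G_g$ for generic branches $g$.*

(b) *Suppose $\tau$ names an element of $K\in V$, and $U_t$ is $|K|^+$-complete for all $t\supseteq s$. Then some condition $(s,A)$ decides $\tau$. In particular, $\mathbb P_T$ adds no bounded subsets of $\kappa$.*

*Proof.* (a) By density, the stems of a generic filter $G$ form a generic branch $g$. Since $G\subseteq G_g$ and $G_g$ is a filter, $G=G_g$.

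Conversely, let $g$ be a generic branch and let $D\in V$ be dense and open. Give a node $t$ rank $0$ if some $(t,A^t)$ belongs to $D$. Recursively, give $t$ rank at most $\rho$ if $U_t$-almost all its immediate successors have rank less than $\rho$.

If a node has no rank, then almost all its immediate successors have no rank. Such a node would be the stem of a condition with no extension in $D$. So every node has a rank.

Shrink the diagonal intersection of the $A^t$ to a selector $A$ along which positive ranks decrease. If $g$ obeys $A$ from $l$, then some $t=g\restriction n$ with $n\ge l$ has rank $0$, and $(t,A^t)\in G_g\cap D$.

(b) Consider the ranks for the set of conditions deciding $\tau$. Suppose some $t\supseteq s$ has positive rank, and take one of least positive rank. Almost all its immediate successors have rank $0$. By completeness, almost all of the associated conditions decide the same value. Gluing their selectors gives a condition with stem $t$ deciding $\tau$, a contradiction. So $s$ has rank $0$. $\square$

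We write $\tau^g$ for $\tau^{G_g}$.

A *reduction* $\pi:T\to T'$ is a map in $V$ that preserves length and inclusion and, at each node $s$, sends $U_s$ to $U'_{\pi(s)}$. Selectors pull back along reductions. Hence reductions send generic branches to generic branches.

A *cover of $V_\alpha$* is a sequence $\langle d_n:n<\omega\rangle$ with union $V_\alpha$, such that each $d_n$ belongs to $V$ and has size less than $\kappa$ there. A cover of $V_\alpha$ yields covers of all $V_\beta$ with $\beta<\alpha$.

### Formulas

By a *formula* we mean an infinitary formula in $V$ with finitely many free variables. It is built from the atomic formulas "$v(n)=\xi$", for $n<\omega$ and $\xi<\lambda$, using negation, set-indexed disjunction and existential quantification. Variables stand for members of ${}^\omega\lambda$. The truth of a quantifier-free formula is absolute between transitive models.

Let $T$ be a Prikry tree, let $p\in\mathbb P_T$, and let $\dot x$ name a member of ${}^\omega\lambda$ or a finite tuple of such. A generic branch $g$ *realizes* $x$ if $p\in G_g$ and $\dot x^g=x$. Call $x$ *realizable* if there is such a branch.

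**Lemma 2.2.**

(a) *In $V$ one can construct a quantifier-free formula $\Gamma_{T,p,\dot x}$ that holds exactly of the realizable $x$.*

(b) *Suppose all selectors of $T$ belong to $V_\alpha$. Let $V^*\supseteq V$ be a transitive model of ZFC containing a cover of $V_\alpha$. Then every realizable $x\in V^*$ is realized by a branch in $V^*$.*

*Proof.* (a) Work in the Boolean completion of $\mathbb P_T$ below $p$. The values $[\![\varphi(\dot x)]\!]$ of quantifier-free formulas form a complete subalgebra $\mathbb A$. For each $\mathbf a\in\mathbb A$ choose a quantifier-free $\varphi_{\mathbf a}$ with value $\mathbf a$. Let $\Gamma$ be the conjunction of all instances in $V$ of
$$\varphi_{\neg\mathbf a}\leftrightarrow\neg\varphi_{\mathbf a},\qquad
\varphi_{\bigvee E}\leftrightarrow\bigvee_{\mathbf a\in E}\varphi_{\mathbf a},\qquad
\varphi_{[\![\dot x(n)=\xi]\!]}\leftrightarrow v(n)=\xi .$$
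Then $p$ forces $\Gamma(\dot x)$.

Conversely, if $\Gamma(x)$ holds, then $\{\mathbf a:\varphi_{\mathbf a}(x)\}$ is a $V$-generic ultrafilter on $\mathbb A$. Extend it to a $V$-generic ultrafilter on the whole algebra. This interprets $\dot x$ as $x$.

(b) Let $\langle d_m:m<\omega\rangle\in V^*$ be the cover. Let $A^m_s$ be the intersection of the sets $A_s$ over all selectors $A\in d_m$, if this intersection belongs to $U_s$. Otherwise let $A^m_s=\operatorname{Suc}(s)$. Each $A^m$ is a selector, and for each $m$ the first case applies to all sufficiently long $s$. So a branch that eventually obeys each $A^m$ is generic.

In $V^*$, form the tree of finite sequences $p\ge p_0\ge\dots\ge p_k$ in which each $p_m=(s_m,B^m)$ satisfies
$$|s_m|\ge m,\qquad p_m\le(s_m,A^m),\qquad p_m\Vdash\dot x\restriction m=x\restriction m .$$
If $g$ realizes $x$, then $G_g$ supplies an infinite branch of this tree. By absoluteness of well-foundedness, there is one in $V^*$. The union $g'$ of its stems satisfies $p_m\in G_{g'}$ for all $m$. So $g'$ is generic and realizes $x$. $\square$

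Part (a) is essentially Solovay's argument. Part (b) plays the role of the interpolation lemma of [DPT].

## 3. A Solovay model at $\kappa$

For $X\subseteq{}^\omega\lambda$, let $V(X)=\bigcup_{\beta>\lambda}L(V_\beta\cup X)$, constructed up to the height of $V$.

**Definition 3.1.** $X$ is a *Solovay set over $V$* if $V(X)\models\mathrm{ZF}$ and there is a family $\mathcal G$ of generic branches of small Prikry trees such that:

1. the models $V[g]$, for $g\in\mathcal G$, are directed under inclusion;
2. $X=\bigcup_{g\in\mathcal G}({}^\omega\lambda\cap V[g])$;
3. for each $\alpha<\lambda$, some $V[g]$ with $g\in\mathcal G$ contains a cover of $V_\alpha$.

Solovay sets exist. Let $\langle d_n:n<\omega\rangle$ be generic for the tree with ultrafilter $D_n$ at every node of length $n$. For $\alpha<\lambda$, the sequence $g_\alpha=\langle d_n\cap V_\alpha:n<\omega\rangle$ is generic for a small tree. By fineness it is a cover of $V_\alpha$. Take $\mathcal G=\{g_\alpha:\alpha<\lambda\}$. The resulting set $X$ lies in a set-generic extension of $V$, so $V(X)\models\mathrm{ZF}$ (see [Gr]).

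Fix an arbitrary Solovay set $X$ with its family $\mathcal G$, and put $N=V(X)$. Then $V[g]\subseteq N$ for $g\in\mathcal G$. Quantifiers in formulas now range over $X$.

**Lemma 3.2.**

(a) *There is a translation, definable in $V$, of formulas into quantifier-free formulas that are equivalent to them on $X$.*

(b) *Let $\psi$ be quantifier-free, let $T$ be a small Prikry tree, and let $\dot x$ be a $\mathbb P_T$-name for a finite tuple from ${}^\omega\lambda$. From these data one can compute in $V$ an ordinal $\alpha<\lambda$ with the following property.*

*Suppose $g$ is generic for $T$, $x=\dot x^g$ is a tuple from $X$, and $\psi(x,y)$ holds for some $y\in X$. Then every transitive ZFC model $V^*\supseteq V$ containing $x$ and a cover of $V_\alpha$ contains some $y\in{}^\omega\lambda$ with $\psi(x,y)$.*

*Proof.* (a) It suffices to eliminate the quantifier in $\exists y\,\psi(x,y)$ for quantifier-free $\psi$. Let $J$ be the set of tuples $\iota=(T',p,\dot x',\dot y')\in V_\lambda$ such that $p\Vdash_{\mathbb P_{T'}}\psi(\dot x',\dot y')$. Write $\Gamma_\iota=\Gamma_{T',p,\dot x'}$. For tuples $x$ from $X$, we claim that
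$$\exists y\in X\ \psi(x,y)\quad\Longleftrightarrow\quad\bigvee_{\iota\in J}\Gamma_\iota(x).$$

If $y$ is a witness, choose $h\in\mathcal G$ with $x,y\in V[h]$. Names for $x,y$ in $V_\lambda$, together with a condition in $G_h$ forcing $\psi$ of them, give $\iota\in J$ with $\Gamma_\iota(x)$.

Conversely, suppose $\Gamma_\iota(x)$. Choose $h\in\mathcal G$ such that $V[h]$ contains $x$ and a cover of a sufficiently large $V_\alpha$. By Lemma 2.2, some $g'\in V[h]$ realizes $x$. Then $(\dot y')^{g'}$ is a witness in $X$.

(b) For each condition of $\mathbb P_T$ that forces some $\Gamma_\iota(\dot x)$, choose one such $\iota\in J$. The chosen indices form a set $J_0$ of size less than $\lambda$. Let $V_\alpha$ contain all selectors of all trees occurring in $J_0$.

Under the hypotheses, $\Gamma_\iota(x)$ holds for some $\iota\in J$. By genericity of $g$, it holds for some $\iota\in J_0$. By Lemma 2.2(b), $V^*$ contains a branch realizing $x$ for this $\iota$, and that branch gives the witness. $\square$

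**Lemma 3.3.**

(a) *Every relation $R\subseteq X^k$ in $N$ has the form $\{x\in X^k:\psi(a,x)\}$, with $\psi$ quantifier-free and $a\in X$.*

(b) *Every subset of $V$ in $N$ belongs to $V[g]$ for some $g\in\mathcal G$. Hence ${}^\omega\lambda\cap N=X$, and $N$ and $V$ have the same sets of rank less than $\kappa$.*

(c) *In $N$, every nonempty set is a surjective image of $\eta\times X$ for some ordinal $\eta$.*

*Proof.* Fix $\beta>\lambda$ and let $B=V_\beta\cup X$, a transitive set. By recursion on $\gamma$, we define in $V$ a set of terms $t(\vec v)$ whose values at tuples from $X$ are exactly the elements of $L_\gamma(B)$. At the same time we define formulas expressing membership and equality between values of terms.

For $L_0(B)=B$, the terms are the variables and constants for the members of $V_\beta$. Membership and equality between them are expressed by quantifier-free formulas. At limit stages, take unions.

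Suppose stage $\gamma$ is complete. Every first-order statement about $L_\gamma(B)$ translates into a formula: replace a quantifier over $L_\gamma(B)$ by a disjunction over terms, followed by quantifiers over their variables. Add a term for each first-order definition of a subset of $L_\gamma(B)$ with old terms as parameters. The required formulas are then obtained as follows.

* Membership of an old term in a new one is the translation of the definition.
* Two terms are equal when they have the same members from $L_\gamma(B)$.
* In general, $t\in t'$ holds when some element of $L_\gamma(B)$ equals $t$ and belongs to $t'$.

This completes the recursion.

Finite tuples from $X$ are coded by single members of $X$. Now (a) follows from Lemma 3.2(a). Part (c) follows because sets of terms are well-orderable and evaluation of terms can be carried out in $N$.

For (b), let $E=t(\vec a)$ be a subset of $V_\beta$. The sequence of quantifier-free formulas expressing "$b\in t(\vec v)$", for $b\in V_\beta$, belongs to $V$. So $E$ belongs to any $V[g]$ containing $\vec a$. The remaining assertions follow from this and Lemma 2.1(b). $\square$

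**Lemma 3.4.** *Let $\mathbb Q\in V_\kappa$ be countably closed, and let $q$ be $\mathbb Q$-generic over $N$. Then $X$ is a Solovay set over $V[q]$, and $V[q](X)=N[q]$.*

*Proof.* Both models are generated by $V$, $q$ and $X$, so they are equal and satisfy ZF. We check that the same family $\mathcal G$ works.

Let $g\in\mathcal G$ be generic for $T$. By Lévy–Solovay, for all sufficiently long $s$ the ultrafilter $U_s$ generates an equally complete ultrafilter in $V[q]$. Putting principal ultrafilters at the shorter nodes makes $T$ a Prikry tree of $V[q]$.

Let $\dot A$ name a selector of this tree. For each long $s$ and each $p\in\mathbb Q$, choose a member of $U_s$ that $p$ forces to be contained in $\dot A_s$, if there is one. Intersecting over $p$ gives a selector in $V$ that refines $\dot A^q$ at all long nodes. So $g$ is generic over $V[q]$.

The poset $\mathbb Q$ is countably closed in $V[g]$, so $V[g]$ and $V[q][g]=V[g][q]$ have the same $\omega$-sequences of ordinals. Finally, evaluating the names in a cover of a sufficiently large $V_\beta$ gives a cover of $(V_\alpha)^{V[q]}$. $\square$

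## 4. A game at one strongly compact cardinal

In this section we work in $V$. Let $\mu$ be regular and uncountable, and let $\theta>\mu$ be strongly compact. A pair $(\mathbb B,\dot S)$ is *$\theta$-suitable* if $\mathbb B$ is $\mu^+$-closed and forces that $\theta$ is regular and that $\dot S$ is a stationary subset of $\theta\cap\operatorname{cof}(\mu)$.

Fix such a pair and put $Z=\mathbb B\times\theta$. A function $F=(F^0,F^1):Z^{i+1}\to Z$ is *admissible* if $F^0(u)\le z$ whenever $u(i)=(z,\xi)$.

The game has $\mu$ rounds. In round $i$:

* Builder plays a $\theta$-complete ultrafilter $U_i$ on $Z^{i+1}$ that projects to each earlier $U_k$ under restriction of sequences.
* Opponent then plays an admissible $F_i:Z^{i+1}\to Z$.

After the play, consider $u=\langle(z_i,\xi_i):i<\mu\rangle\in Z^\mu$, and write $(z_i',\eta_i)=F_i(u\restriction(i+1))$. Call $u$ *good* if:

1. $z_i\le z_k'$ whenever $k<i$;
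2. the $\xi_i$ are strictly increasing with supremum $\delta$, and $\eta_i<\delta$ for all $i$;
3. some lower bound of $\{z_i:i<\mu\}$ forces $\delta\in\dot S$.

Builder wins if some $\theta$-complete ultrafilter on $Z^\mu$ projects to every $U_i$ and contains the set of good sequences.

**Theorem 4.1.** *Builder has a winning strategy.*

*Proof.* Let $\Omega$ consist of all subsets of $Z^{i+1}$ and all admissible functions on $Z^{i+1}$, for $i<\mu$. Let $j:V\to M$ be the ultrapower by a fine $\theta$-complete ultrafilter on $P_\theta(\Omega)$. Then $M$ is closed under $\mu$-sequences and $j$ fixes the ordinals up to $\mu$. There is $\sigma\in M$ with
$$j``\Omega\subseteq\sigma,\qquad |\sigma|^M<j(\theta).$$
All forcing in this proof is with $j(\mathbb B)$ over $M$. Let $K=H_\chi^M$, where $\chi$ is sufficiently large and regular in $M$.

We use one observation. Given at most $\mu$ conditions, closure implies that densely many conditions either extend all of them or are incompatible with one of them. So a generic filter containing them contains a common lower bound.

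*Preparation.* Let $G$ be generic over $M$. It adds no $\mu$-sequences, and $j(\theta)$ is inaccessible in $M$ and regular in $M[G]$. By (F2), in $M[G]$ there is $P\prec(K,\in,G)$ with
$$\sigma,\ j(\theta),\ j(\mathbb B)\in P,\qquad P^{<\mu}\subseteq P,\qquad P\cap j(\theta)\in j(\dot S)^G .$$
Fix a name $\dot P$, an ordinal $\delta$, and a condition $r^*$ forcing these statements together with $\dot P\cap j(\theta)=\delta$. Then $\delta$ has cofinality $\mu$ in $M$. Fix an increasing sequence $\langle\xi_i:i<\mu\rangle$ cofinal in $\delta$.

Any member of $P$ whose size in $M$ is less than $j(\theta)$ is a subset of $P$. So $r^*$ forces:

$(*)$ $\dot P$ contains every member of $\sigma$, and every function in $M$ from $\mathcal P(\sigma)^M$ to $\sigma$.

*The strategy.* Builder privately chooses conditions $z_i\in j(\mathbb B)$ and a descending sequence of conditions $r_i\le r^*$. Write
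$$u_i=\langle(z_k,\xi_k):k\le i\rangle,\qquad (z_i',\eta_i)=j(F_i)(u_i).$$
She maintains
$$U_i=\{A\subseteq Z^{i+1}:u_i\in j(A)\},\qquad z_i\le z_k'\ \text{ for }k<i,\qquad r_i\Vdash z_i\in\dot P\ \wedge\ z_i'\in\dot G .$$
She announces $U_i$ first, and chooses $z_i$ only after seeing $F_i$.

In round $i$, let $r\le r^*$ be a lower bound of the earlier $r_k$. Let $L$ be the set of lower bounds of $\{z_k':k<i\}$. For $z\in L$, put
$$u(z)=\langle(z_k,\xi_k):k<i\rangle^\frown(z,\xi_i),\qquad \operatorname{tp}(z)=\{A\in\sigma:u(z)\in A\}.$$
Let $\mathcal F$ be the nonempty set of members of $\sigma$ that are, in $M$, admissible functions on $j(Z)^{i+1}$. All these objects belong to $M$.

**Claim.** There is $\tau\in\mathcal P(\sigma)^M$ such that for every $F\in\mathcal F$ there are $z\in L$ and $r'\le r$ with
$$\operatorname{tp}(z)=\tau,\qquad r'\Vdash z\in\dot P\ \wedge\ F^0(u(z))\in\dot G .$$

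*Proof of the Claim.* Otherwise choose in $M$ a counterexample $F_\tau\in\mathcal F$ for each $\tau$. For $z\in L$ let
$$h(z)=F^0_{\operatorname{tp}(z)}(u(z)).$$
Then $h(z)\le z$, so the range of $h$ is dense in the open set $L$.

Let $G\ni r$ be generic over $M$. It contains all $z'_k$ for $k<i$, so it meets $L$. Hence $h(z)\in G$ for some $z\in L$.

By $(*)$ and the closure of $P$, all parameters in the definitions of $L$ and $h$ belong to $P$. Since $P\prec(K,\in,G)$, there is such a $z$ in $P$. Some $r'\le r$ forces $z\in\dot P$ and $h(z)\in\dot G$. This contradicts the choice of $F_\tau$ for $\tau=\operatorname{tp}(z)$. $\square$

Builder takes $\tau$ as in the Claim and plays
$$U_i=\{A\subseteq Z^{i+1}:j(A)\in\tau\}.$$
Some $z\in L$ has $\operatorname{tp}(z)=\tau$, and for every such $z$ the set $U_i$ is the ultrafilter derived from $j$ and $u(z)$. So the move is legal.

When Opponent plays $F_i$, we have $j(F_i)\in\mathcal F$. The Claim then supplies $z_i$ and $r_i$.

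*The outcome.* The sequence $u=\langle(z_i,\xi_i):i<\mu\rangle$ belongs to $M$. We check that in $M$ it is good for $j(\langle F_i:i<\mu\rangle)=\langle j(F_i):i<\mu\rangle$.

Clause 1 was maintained. The condition $r_i$ forces that $u_i$ and $j(F_i)$ belong to $\dot P$. So it forces $\eta_i\in\dot P\cap j(\theta)=\delta$, which gives clause 2. A lower bound of the $r_i$ forces all the $z'_i$ into $\dot G$, so it has an extension below all of them. This extension forces $\delta\in j(\dot S)$, which gives clause 3.

Thus $\{A\subseteq Z^\mu:u\in j(A)\}$ witnesses that Builder wins. $\square$

## 5. Playing all the games at once

Let $N=V(X)$ as before, and let $\mu<\kappa_0$ be regular and uncountable. Fix a sequence $\langle(\mathbb B_n,\dot S_n):n<\omega\rangle\in N$ such that each pair belongs to $V_{\kappa_{n+1}}$ and is $\kappa_n$-suitable in $V$. The sequence itself need not belong to $V$. In $N$, form the full products
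$$\mathbb B=\prod_n\mathbb B_n,\qquad\Pi=\prod_n\kappa_n .$$

Let $Y\in N$ be nonempty. A *position* is a pair
$$\big(\langle w_k:k<i\rangle,\ \langle(z_k,f_k):k\le i\rangle\big)\in N,$$
where $i<\mu$, $w_k\in\mathbb B\times\Pi\times Y$, and $(z_k,f_k)\in\mathbb B\times\Pi$. A *rule* is a function $\Sigma\in N$ assigning to each such position a nonempty set of triples $(z',e,y)\in\mathbb B\times\Pi\times Y$ with $z'\le z_i$.

**Theorem 5.1.** *For every rule $\Sigma$, there are in $N$ sequences $\langle(z_i,f_i):i<\mu\rangle$ and $\langle w_i:i<\mu\rangle$ with*
$$w_i=(z_i',e_i,y_i)\in\Sigma\big(\langle w_k:k<i\rangle,\langle(z_k,f_k):k\le i\rangle\big)\quad\text{for all }i<\mu,$$
*such that for all but finitely many $n$:*

1. *$z_i(n)\le z_k'(n)$ whenever $k<i<\mu$;*
2. *$\langle f_i(n):i<\mu\rangle$ is strictly increasing with supremum $\delta_n$, and $e_i(n)<\delta_n$ for all $i$;*
3. *some lower bound of $\{z_i(n):i<\mu\}$ forces $\delta_n\in\dot S_n$.*

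*Proof.* We build in $V$ a small Prikry tree from Builder's strategies. A suitable generic branch in $N$ will give the required sequences.

**Step 1: Expressing the rule by a formula.**

We may assume $Y=X$. Indeed, fix in $N$ a surjection $\pi:\eta\times X\to Y$. For a position $Q$, let $\xi(Q)$ be the least $\xi$ such that some triple in $\Sigma(Q)$ has its last entry in $\pi``(\{\xi\}\times X)$. At $Q$, read an entry $x\in X$ as $\pi(\xi(Q),x)$. This recursively translates positions over $X$ into positions over $Y$. Pulling $\Sigma$ back gives a rule over $X$, and it suffices to prove the theorem for that rule.

Identify a triple $(z',e,y)$ with the sequence $n\mapsto(z'(n),e(n),y(n))$, and hence with a member of $X$.

Say that $x\in X$ *codes* $\tau^g$ if $x=\langle(T,\tau)\rangle^\frown g$, where $T$ is a small Prikry tree, $\tau\in V_\lambda$ is a $\mathbb P_T$-name, and $g$ is generic for $T$. Decoding can be carried out in $N$. By Lemma 3.3, there are $a\in X$ and a quantifier-free $\psi$ such that, for $x,w\in X$,
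$$\psi(a,x,w)\iff x\text{ codes a position }Q\text{ and }w\in\Sigma(Q).\tag{5.1}$$

**Step 2: A base tree.**

We find a small Prikry tree $T^*$, a generic branch $b\in N$, and an assignment $t\mapsto(\mathbb B_t,\dot S_t)$ in $V$ such that:

* $a\in V[b]$;
* the ultrafilters at nodes of length $n$ are $\kappa_n$-complete;
* if $|t|=n+1$, then $(\mathbb B_t,\dot S_t)\in V_{\kappa_{n+1}}$ is $\kappa_n$-suitable;
* $(\mathbb B_{b\restriction(n+1)},\dot S_{b\restriction(n+1)})=(\mathbb B_n,\dot S_n)$ for every $n$.

Start with $h\in\mathcal G$ such that $V[h]$ contains $a$ and the given sequence of pairs. Take a name for this sequence whose $n$th term is forced to be a $\kappa_n$-suitable pair of $V$ lying in $V_{\kappa_{n+1}}$. Choose $0=l_{-1}<l_0<l_1<\cdots$ in $V$ so that, in the tree of $h$, the ultrafilters at nodes of length at least $l_n$ are $\kappa_{n+2}$-complete.

By Lemma 2.1(b), each node of length $l_n$ is the stem of a condition deciding the $n$th pair. Assign that pair to the node. Since $h$ eventually obeys the diagonal intersection of the selectors involved, the assignment is correct along $h$ for all but finitely many $n$. For each exceptional $n$, assign the correct pair to every node of length $l_n$. The assignment still belongs to $V$.

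Now regard the block of coordinates $[l_{n-1},l_n)$ as a single $n$th coordinate, equipped with the iterated sum of the original ultrafilters. At the root, use a principal ultrafilter instead. This is $T^*$, and $b$ is the regrouped branch $h$. Away from the root, every selector of $T^*$ is refined by one induced by a selector of the original tree. So $b$ is generic, and $V[b]=V[h]$.

Fix a $\mathbb P_{T^*}$-name $\dot a$ for a member of ${}^\omega\lambda$ with $\dot a^b=a$. For each $t$ of length $n+1$, fix in $V$ a winning strategy for Builder in the game for $\kappa_n$ and $(\mathbb B_t,\dot S_t)$.

**Step 3: A tower of trees.**

This step takes place entirely in $V$. For $i\le\mu$ and $\alpha<\lambda$, let $T(i,\alpha)$ be the tree of finite initial segments of sequences
$$\langle b_0,d_0,u_0,\ b_1,d_1,u_1,\ \dots\rangle$$
such that, for each $n$,
$$t_n=\langle b_0,\dots,b_n\rangle\in T^*,\qquad d_n\in P_{\kappa_n}(V_\alpha),\qquad u_n\in(\mathbb B_{t_n}\times\kappa_n)^i .$$
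The *base part* of a node or branch is its sequence of $b$-coordinates. For $k\le i$ and $\beta\le\alpha$, the *restriction* $T(i,\alpha)\to T(k,\beta)$ replaces $d_n$ by $d_n\cap V_\beta$ and $u_n$ by $u_n\restriction k$.

At a node of length $3n$, we always use the ultrafilter of $T^*$ at its base part. At a node of length $3n+1$, we always use $D^\alpha_n$. Therefore, once the remaining ultrafilters are specified, every generic branch has a generic base part, and its $d$-coordinates form a cover of $V_\alpha$.

Call nodes $s$ of length $3n+2$ *game nodes*. The base part $t$ of $s$ determines a set $Z_s=\mathbb B_t\times\kappa_n$, a game, and a winning strategy.

By recursion on $i<\mu$ we define:

* a nondecreasing sequence of ordinals $\alpha_i<\lambda$;
* ultrafilters $U_{i,s}$ at the game nodes $s$ of $T_i=T(i+1,\alpha_i)$;
* a $\mathbb P_{T_i}$-name $\dot w_i$ and a selector $A^i$ of $T_i$;
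* admissible functions $F_{i,s}:Z_s^{i+1}\to Z_s$ for the game nodes $s$ of $T_i$.

Write $s|k$ for the restriction of a node or branch to $T_k$. We maintain:

$(**)$ For every game node $s\in T_i$, the sequence $\langle U_{k,s|k},F_{k,s|k}:k\le i\rangle$ is a partial play following the strategy attached to $s$.

*Builder's moves.* At stage $i$, let $\beta_i=\sup_{k<i}\alpha_k$ and $T_i^-=T(i+1,\beta_i)$. For a game node $s\in T_i^-$, the sequence $\langle U_{k,s|k},F_{k,s|k}:k<i\rangle$ follows the attached strategy. Put the strategy's next ultrafilter at $s$. This makes $T_i^-$ a small Prikry tree, and its restrictions to the earlier $T_k$ are reductions.

*A name for the response.* A generic branch $g$ of $T_i^-$ determines $w_k=\dot w_k^{\,g|k}$ for $k<i$. It also determines $(z_k,f_k)$ for $k\le i$, by
$$u_n(k)=(z_k(n),f_k(n)).\tag{5.2}$$
Let $\tau_i\in V_\lambda$ name the pair $(\langle w_k:k<i\rangle,\langle(z_k,f_k):k\le i\rangle)$. Let $\dot x_i$ name its code $\langle(T_i^-,\tau_i)\rangle^\frown g$. We evaluate $\dot a$ using the base part.

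Choose $\alpha_i\ge\beta_i$ at least as large as the ordinal given by Lemma 3.2(b) for $\psi$, $T_i^-$ and $(\dot a,\dot x_i)$. At a game node $s\in T_i$, let $U_{i,s}$ be the ultrafilter at its restriction to $T_i^-$. Then $T_i\to T_i^-$ is a reduction, so we may view $\dot a$ and $\dot x_i$ as $\mathbb P_{T_i}$-names.

By the maximal principle, choose a $\mathbb P_{T_i}$-name $\dot w_i$ for a member of ${}^\omega\lambda$ such that the following is forced: if some $w\in{}^\omega\lambda$ in the extension satisfies $\psi(\dot a,\dot x_i,w)$, then $\dot w_i$ does.

*Opponent's moves.* Let $s^\frown u\in T_i$ have length $3n+3$. The ultrafilters at this node and all its extensions are $\kappa_{n+1}$-complete, whereas $|Z_s|<\kappa_{n+1}$. Apply Lemma 2.1(b) at all such nodes, for all $n$, and take the diagonal intersection. We obtain a selector $A^i$ such that each $(s^\frown u,A^i)$ decides whether $\dot w_i(n)$ is a triple whose first two entries form a member of $Z_s$, and if so decides that member.

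Write $u(i)=(z,\xi)$. If the decided member exists and is $(z',\eta)$ with $z'\le z$, put $F_{i,s}(u)=(z',\eta)$. Otherwise put $F_{i,s}(u)=u(i)$. This function is admissible, so $(**)$ holds. The recursion is complete.

*The final tree.* Let $\alpha_\mu=\sup_{i<\mu}\alpha_i<\lambda$ and $T_\mu=T(\mu,\alpha_\mu)$. Each game node $s\in T_\mu$ determines a complete play $\langle U_{i,s|i},F_{i,s|i}:i<\mu\rangle$ won by Builder. Put at $s$ an ultrafilter witnessing the win. Then $T_\mu$ is a small Prikry tree, and each restriction $T_\mu\to T_i$ is a reduction.

All ultrafilters of $T_\mu$ are $\kappa_0$-complete, and $\mu<\kappa_0$. So there is a single selector $A$ of $T_\mu$ that refines the pullbacks of all the $A^i$ and allows only good sequences at game nodes.

**Step 4: A branch in $N$ above $b$.**

Let $\dot b$ be the $\mathbb P_{T_\mu}$-name for the base part. Let $\Gamma$ be the formula of Lemma 2.2(a) for $\dot b$ and the weakest condition. We claim that $\Gamma(b)$ holds.

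Otherwise some $(t,B)\in G_b$ forces that the generic branch of $T^*$ fails $\Gamma$. Choose $s\in T_\mu$ of length $3|t|$ with base part $t$, and a selector $B'$ that imposes $B$ on the base coordinates. Take a generic branch $g'$ of $T_\mu$ with $(s,B')\in G_{g'}$. Its base part $b'$ is generic for $T^*$ and satisfies both $(t,B)\in G_{b'}$ and $\Gamma(b')$. This is a contradiction.

Some $V[h]$ with $h\in\mathcal G$ contains $b$ and a sufficiently large cover. By Lemma 2.2(b), there is therefore a generic branch $g\in N$ of $T_\mu$ with base part $b$.

**Step 5: Verification.**

Define $(z_i,f_i)$ from $g$ by (5.2), and let $w_i=\dot w_i^{\,g|i}$. These sequences belong to $V[g]\subseteq N$. By Step 2, $(z_i,f_i)\in\mathbb B\times\Pi$.

We show by induction that the $w_i$ follow $\Sigma$. If this holds below $i$, then $x_i=\dot x_i^{\,g|i}\in X$ codes the position at stage $i$. By (5.1), some $w\in X$ satisfies $\psi(a,x_i,w)$. The model $V[g|i]$ contains $a$, $x_i$ and a cover of $V_{\alpha_i}$. By the choice of $\alpha_i$, it contains such a $w$. Hence $\psi(a,x_i,w_i)$ holds. Since $w_i\in X$, (5.1) shows that $w_i=(z_i',e_i,y_i)$ is allowed by $\Sigma$.

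Finally, choose $n^*$ such that $g$ obeys $A$ from $3n^*$. Fix $n\ge n^*$, and write $g\restriction(3n+3)=s^\frown u_n$. For every $i<\mu$, the condition $((s^\frown u_n)|i,A^i)$ belongs to $G_{g|i}$. Since $z_i'\le z_i$, the definition of $F_{i,s|i}$ gives
$$(z_i'(n),e_i(n))=F_{i,s|i}(u_n\restriction(i+1)).$$
Also, $u_n$ is good for the play attached to $s$. The three clauses of goodness are now exactly conclusions 1–3. $\square$

**Corollary 5.2.** *$N\models\mathrm{DC}_\nu$ for every $\nu<\kappa$.*

*Proof.* Take a regular uncountable $\mu$ with $\nu\le\mu<\kappa$, and pass to a tail of the $\kappa_n$'s above $\mu$. Apply Theorem 5.1 with trivial posets and the sets $\kappa_n\cap\operatorname{cof}(\mu)$, letting the rule make the dependent choices in the coordinate $Y$. $\square$

Since $V_\kappa$ is well-orderable and gains no new elements in $N$, the product $\mathbb B$ is $\mu^+$-closed in $N$. By (F1), the extensions in the next corollary do not change $\Pi$ or $\Pi^{<\mu}$.

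**Corollary 5.3.** *Let $G$ be $\mathbb B$-generic over $N$, with coordinates $G_n$. Let $\mathbb R$ be $\mu^+$-closed in $N[G]$, and let $H$ be $\mathbb R$-generic over $N[G]$. For every $\Phi:\Pi^{<\mu}\to\Pi$ in $N[G][H]$, there is a sequence $\vec f=\langle f_i:i<\mu\rangle\in N$ of members of $\Pi$ such that, for all but finitely many $n$:*

* *$\langle f_i(n):i<\mu\rangle$ is strictly increasing with supremum $\delta_n\in\dot S_n^{G_n}$;*
* *$\Phi(\vec f\restriction(i+1))(n)<\delta_n$ for all $i<\mu$.*

*Proof.* Work in $N$. Let $p\in\mathbb B*\dot{\mathbb R}$ force the hypotheses on $\dot{\mathbb R}$ and $\dot\Phi$. We find an extension of $p$ forcing the conclusion. Replace each $\mathbb B_n$ by its cone below the corresponding coordinate of $p$.

We define a rule with $Y=\mathbb B*\dot{\mathbb R}$. Consider a position at stage $i$ whose earlier $Y$-entries $(q_k,\dot r_k)$ form a descending sequence below $p$. Call $n$ *active* if $z_i(n)\le q_k(n)$ for all $k<i$. There is a lower bound $q$ of the $q_k$ with $q(n)=z_i(n)$ for all active $n$.

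The condition $q$ forces that the $\dot r_k$ are descending. So there is $(q_i,\dot r_i)$ below $p$ and all the earlier conditions, with $q_i\le q$, that decides $\dot\Phi(\langle f_k:k\le i\rangle)$ to be some $e\in\Pi$. Put
$$z'(n)=\begin{cases}q_i(n)&\text{if $n$ is active},\\ z_i(n)&\text{otherwise.}\end{cases}$$
The rule allows all triples $(z',e,(q_i,\dot r_i))$ obtainable in this way. At other positions it allows every triple with $z'\le z_i$.

Apply Theorem 5.1, and suppose its conclusions hold for $n\ge n^*$. By induction on $i$, conclusion 1 shows that each such $n$ is active at every stage. Thus
$$z_i(n)\ge q_i(n)\ge z_{i+1}(n)\qquad(i<\mu,\ n\ge n^*).$$
By conclusion 3, the $q_i$ have a lower bound $q$ with $q(n)\Vdash\delta_n\in\dot S_n$ for all $n\ge n^*$. Extend $q$ to a lower bound of all the $(q_i,\dot r_i)$. By conclusion 2, this condition forces that $\vec f$ is as required. $\square$

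## 6. Proof of Theorem 1.1

### 6.1. The model

Let $X$ be the Solovay set constructed after Definition 3.1, and let $N=V(X)$. Put $\kappa_{-1}=\omega_1$. In $V$, let $\mathbb C_0$ be trivial and let
$$\mathbb C_{n+1}=\mathbb C_n*\dot{\operatorname{Col}}(\kappa_{n-1},{<}\kappa_n).$$
Let $\mathbb C$ be the inverse limit, computed in $N$. Let $c$ be $\mathbb C$-generic over $N$, and let $c_m$ be the induced generic on $\mathbb C_m$.

By Lemma 3.4, $X$ is a Solovay set over $V[c_m]$, and $N[c_m]=V[c_m](X)$. In $V[c_m]$, the cardinals $\kappa_n$ with $n\ge m$ are strongly compact and $\lambda$ is inaccessible. So all results of Sections 3–5 apply to $N[c_m]$.

In $N[c_m]$ we have $\kappa_{m-1}=\aleph_{m+1}$, and the rest of $\mathbb C$ is the full-support iteration of the remaining collapses. It is $\aleph_{m+1}$-closed. Corollary 5.2, (F1) and Lemma 3.3(b) therefore give the following facts about $N[c]$:

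* $\mathrm{DC}_\nu$ holds for all $\nu<\kappa$;
* $\kappa_n=\aleph_{n+2}$ for all $n$, and $\kappa=\aleph_\omega$;
* every subset of $\aleph_m$ belongs to $V[c_m]$, and GCH holds below $\aleph_\omega$.

In $N[c]$, let $\mathbb R$ consist of all functions from ordinals below $\kappa^+$ into $X$, ordered by extension. By choice for families of size less than $\kappa$, fewer than $\kappa$ ordinals below $\kappa^+$ are bounded in $\kappa^+$. So $\mathbb R$ is $\nu^+$-closed for every $\nu<\kappa$. Let $H$ be generic for it, and put
$$W=N[c][H].$$
By (F1), $H$ adds no sequences of length less than $\kappa$ of elements of $N[c]$.

The generic $H$ gives a surjection from $(\kappa^+)^{N[c]}$ onto $X$. By Lemma 3.3(c), every set of $N$ is well-orderable in $W$. Every nonempty set of $W$ is the image of a set of names in $N$. Hence $W\models\mathrm{ZFC}$. Moreover, in $W$,
$$2^{\aleph_\omega}=\aleph_\omega^{\aleph_0}\le|X|\le\aleph_{\omega+1}.$$

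We may choose $c*H$ generic over the extension of $V$ in which $X$ was constructed. Then $W$ is a ZFC model between $V$ and a set-generic extension of $V$. So $W$ is itself a set-generic extension of $V$ [J, Lemma 15.43].

### 6.2. Separating the stationary sets

Fix $m\ge1$ and let $\mu=\aleph_m^W$. Replace $V$ and $N$ by $V[c_m]$ and $N[c_m]$, and renumber the remaining cardinals and collapses. We keep the notation above, now with $\kappa_{-1}=\mu^+$. Thus $\kappa_{-1},\kappa_0,\kappa_1,\dots$ are exactly the cardinals of $W$ strictly between $\mu$ and $\aleph_\omega$.

In $W$, let $S_n\subseteq\kappa_n\cap\operatorname{cof}(\mu)$ be stationary for $-1\le n<\omega$. This sequence belongs to $N[c]$, and $S_n\in V[c_{n+2}]$. To apply Corollary 5.3, we shrink the sets $S_n$ with $n\ge0$ so that they depend on different factors of a product.

In $V$, let $\mathbb T_n$ be the term poset of $\mathbb C_n$-names for conditions in $\operatorname{Col}(\kappa_{n-1},{<}\kappa_n)$. It is taken modulo forced equality and ordered by forced extension. We may assume $\mathbb T_n\subseteq V_{\kappa_n}$. Taking unions shows that $\mathbb T_n$ is $\kappa_{n-1}$-closed.

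For $\gamma<\kappa_n$, splitting a condition according to whether the ordinal being collapsed is below $\gamma$ gives
$$\mathbb T_n\cong\mathbb T_n^{<\gamma}\times\mathbb T_n^{\ge\gamma},\qquad|\mathbb T_n^{<\gamma}|<\kappa_n .$$
Each term involves at most $|\mathbb C_n|\cdot\kappa_{n-1}$ ordinals. So $\mathbb T_n=\bigcup_{\gamma<\kappa_n}\mathbb T_n^{<\gamma}$, and the $\Delta$-system lemma shows that $\mathbb T_{\le n}=\prod_{k\le n}\mathbb T_k$ is $\kappa_n$-c.c. By Easton's lemma, $\mathbb T_{\le n+1}$ preserves the regularity of $\kappa_n$.

Let $\mathbb T=\prod_n\mathbb T_n$, computed in $N$. It is $\mu^+$-closed. The natural maps $\mathbb T\to\mathbb C$ and $\mathbb T_{<n}\to\mathbb C_n$ are projections, by mixing names in each coordinate.

The quotient $\mathbb T_{<n}/c_n$ is $\mu^+$-closed in $V[c_n]$. Indeed, a descending sequence in it of length at most $\mu$ belongs to $V$, and its coordinatewise union again projects into $c_n$.

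Force over $W$ with the quotient $\mathbb T/c\in N[c]$, obtaining $G$. Then $G$ is $\mathbb T$-generic over $N$. By the product lemma, $H$ is $\mathbb R$-generic over $N[G]$.

The poset $\mathbb R$ is still $\mu^+$-closed in $N[G]$. To see this, take in $N[G]$ a sequence of at most $\mu$ elements of $\mathbb R$. By (F1), we can choose $\mathbb C$-names for its entries, and the sequence of names belongs to $N$. So the original sequence belongs to $N[c]$.

Now fix $n\ge0$. In $V[c_{n+2}]$ we have $|\beta|^{<\mu}<\kappa_n$ for all $\beta<\kappa_n$, since $\kappa_n$ is inaccessible in $V$ and no $\mu$-sequences have been added. By (F3), $S_n$ remains stationary in the extension of $V$ by the $\mathbb T_{\le n+1}$-part of $G$. By the $\kappa_{n+1}$-c.c., there is $\gamma_{n+1}<\kappa_{n+1}$ such that $S_n$ has a name in
$$\mathbb T_{\le n}\times\mathbb T_{n+1}^{<\gamma_{n+1}}.$$

Choose these ordinals in $N[G]$, and set $\gamma_0=0$. By (F1), the sequence $\langle\gamma_n:n<\omega\rangle$ belongs to $N$. Define
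$$\mathbb B_n=\mathbb T_n^{\ge\gamma_n}\times\mathbb T_{n+1}^{<\gamma_{n+1}}\in V_{\kappa_{n+1}}.$$
Then $\mathbb T\cong\prod_n\mathbb B_n$ in $N$. Let $G_n$ be the induced generic on $\mathbb B_n$. Each $\mathbb B_n$ is $\mu^+$-closed. Being a factor of $\mathbb T_{\le n+1}$, it preserves the regularity of $\kappa_n$.

The set $S_n$ is stationary in $V[G_n][G_0\times\dots\times G_{n-1}]$. This is an extension of $V[G_n]$ by a poset of size less than $\kappa_n$. So $S_n$ is a union of fewer than $\kappa_n$ sets from $V[G_n]$: for each condition in the small generic, take the ordinals it forces into $S_n$. One of these sets, $S_n'\subseteq S_n$, is stationary.

Choose a $\mathbb B_n$-name $\dot S_n'\in V_{\kappa_{n+1}}$ for $S'_n$. By mixing it with the name for $\kappa_n\cap\operatorname{cof}(\mu)$, we may assume that $(\mathbb B_n,\dot S'_n)$ is $\kappa_n$-suitable. Making these choices in $N[G]$ and using (F1) once more, we obtain
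$$\langle(\mathbb B_n,\dot S'_n):n<\omega\rangle\in N .$$
Thus Corollary 5.3 applies to these pairs and to $N[G][H]\supseteq W$.

### 6.3. The tight structure

Let $\mathfrak A$ be an algebra in $W$, expanded by a constant for $\langle\kappa_n:-1\le n<\omega\rangle$. Write $\operatorname{Sk}$ for Skolem hulls in $\mathfrak A$. In $W$, define $\Phi:\Pi^{<\mu}\to\Pi$ by
$$\Phi(\langle f_k:k<i\rangle)(n)=\sup\big(\operatorname{Sk}(\mu\cup\{f_k:k<i\})\cap\kappa_n\big).$$

Corollary 5.3 gives a sequence $\vec f\in N\subseteq W$ whose stated properties hold for all $n\ge n^*$, for some $n^*$. The generic $G$ is no longer needed, and we work in $W$. Let
$$M=\operatorname{Sk}(\mu\cup\{f_i:i<\mu\}).$$
Then $|M|=\mu$. For $n\ge n^*$, each element of $M\cap\kappa_n$ is at most $\Phi(\vec f\restriction(i+1))(n)<\delta_n$ for some $i$. Also $f_i(n)\in M$ for all $i$. Hence
$$\sup(M\cap\kappa_n)=\sup_{i<\mu}f_i(n)=\delta_n\in S_n\qquad(n\ge n^*).$$

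We handle the remaining coordinates $l=n^*-1,\dots,0,-1$ in decreasing order, by Baumgartner's standard argument. Since $|M|<\kappa_l$, there is $\delta\in S_l$ with $\operatorname{Sk}(M\cup\delta)\cap\kappa_l=\delta$. Replace $M$ by $\operatorname{Sk}(M\cup C)$, where $C$ is a cofinal subset of $\delta$ of size $\mu$. The supremum at $\kappa_l$ becomes $\delta$.

The suprema at $\kappa_n$ for $n>l$ do not change. Indeed, fix a Skolem term with parameters in the old $M$, and let its other arguments range over $\kappa_l$. Its values below $\kappa_n$ are bounded in $\kappa_n$, and by elementarity the old $M$ contains a bound.

The final $M$ satisfies $\sup(M\cap\kappa_n)\in S_n$ for all $n\ge-1$. It remains to check that it is tight. Let $h\in\prod_n(M\cap\kappa_n)$. Since $\mu$ is regular and uncountable, there is a single $i<\mu$ with $h(n)<f_i(n)$ for all $n\ge n^*$. Use the values $h(n)+1$ at the finitely many earlier coordinates. The resulting function belongs to $M$ and lies pointwise above $h$.

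So $\langle S_n:-1\le n<\omega\rangle$ is tightly stationary in $W$. Since $m\ge1$ was arbitrary, Theorem 1.1 is proved. $\blacksquare$

## 7. Consequences

Corollary 1.2 follows from Theorem 1.1 and the counterexample of [CFM2].

For the remaining statements, recall that a *scale* on $\prod_n\tau_n$ is a sequence $\vec f=\langle f_\alpha:\alpha<\eta\rangle$ that is increasing and cofinal modulo finite sets. It is *continuous* if $f_\delta$ is an exact upper bound of $\vec f\restriction\delta$ whenever $\delta$ has uncountable cofinality and such a bound exists. It is *tree-like* if $f_\alpha(n+1)=f_\beta(n+1)$ implies $f_\alpha(n)=f_\beta(n)$.

We use the following fact from [CFM1]; see also [B2, §2.3]. If $M$ is tight, $\vec f\in M$, and $\chi_M\in\prod_n\tau_n$, then $\chi_M$ is an exact upper bound of $\vec f\restriction\sup(M\cap\eta)$. Exact upper bounds are unique modulo finite sets.

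*Proof of Corollary 1.3.* The implication we need is due to Chen [Ch1]; we include the argument. Suppose $\vec f$ is a continuous tree-like scale of length $\eta$ on $\prod_n\tau_n$, where $\vec\tau$ is a subsequence of the $\aleph_n$'s. We may assume $\tau_0>\aleph_1$.

There are functions $F_n:\tau_{n+1}\to\tau_n$ with $F_n(f_\alpha(n+1))=f_\alpha(n)$ for all $\alpha$. Choose a stationary set $S_{n+1}\subseteq\tau_{n+1}\cap\operatorname{cof}(\omega_1)$ on which $F_n$ has a constant value $h(n)$. At the other $\aleph_k$ with $k\ge2$, use all ordinals of cofinality $\omega_1$.

Theorem 1.1 gives a tight $M$ containing $\vec\tau$, $\vec f$ and $h$, whose suprema lie in these sets. Put $\delta=\sup(M\cap\eta)$. The function $\chi_M$ is an exact upper bound of $\vec f\restriction\delta$, and its values have uncountable cofinality. So $\delta$ has uncountable cofinality, and by continuity $f_\delta(n)=\chi_M(n)$ for all large $n$. For all large $n$ we then have
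$$\chi_M(n)=f_\delta(n)=F_n(\chi_M(n+1))=h(n)\in M\cap\tau_n,$$
which is impossible. $\square$

Finally, the value of $\aleph_\omega^{\aleph_0}$ in our model is the only possible one. In contrast, Adkisson and Sinapova [AS] showed that the corresponding statement for mutual stationarity is consistent with the failure of the singular cardinal hypothesis at $\aleph_\omega$.

**Proposition 7.1 (ZFC).** *If every sequence of stationary sets $S_n\subseteq\aleph_n\cap\operatorname{cof}(\omega_1)$, $n\ge2$, is tightly stationary, then $\aleph_\omega^{\aleph_0}=\aleph_{\omega+1}$.*

*Proof.* By Shelah [Sh], there is an infinite $I\subseteq\omega\setminus2$ such that $\prod_{n\in I}\aleph_n$ carries a scale $\vec f$ of length $\aleph_{\omega+1}$. For $n\in I$, split $\aleph_n\cap\operatorname{cof}(\omega_1)$ into disjoint stationary sets $S_{n,\xi}$, for $\xi<\aleph_n$.

For each $h\in\prod_{n\in I}\aleph_n$, choose a tight $M_h$ containing $\vec f$ with $\sup(M_h\cap\aleph_n)\in S_{n,h(n)}$ for all $n\in I$. The ordinal $\sup(M_h\cap\aleph_{\omega+1})$ determines these suprema modulo finite sets, and hence determines $h$ modulo finite sets. Each equivalence class has size $\aleph_\omega$. Therefore $\aleph_\omega^{\aleph_0}=|\prod_{n\in I}\aleph_n|\le\aleph_{\omega+1}$. $\square$
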